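\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conj*}{Conjecture}

\DeclareMathOperator{\Op}{\mathcal{O}p}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\Rreg}{\mathcal{R}_{\mathrm{reg}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[$h$-Principle for Horizontal Immersions]{The $h$-Principle for Horizontal Immersions without Overregularity}
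\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary smooth distribution, we prove that every formal $\Omega$-regular horizontal immersion of a manifold, open or closed, is homotopic to a genuine horizontal immersion, and that the same holds in families. This removes the overregularity hypothesis from Gromov's approximation theorem, with no assumption on dimensions and no genericity. It also gives the $h$-principle for quaternionic contact structures in the critical dimension.
\end{abstract}

\maketitle

\section{Introduction}
Let $\D\subset TM$ be a smooth distribution of rank $n$ and corank $p\ge1$, and let $\Sigma$ be a manifold of dimension $k\ge 1$. A map $u:\Sigma\to M$ is \emph{horizontal} if $du$ takes values in $\D$. The curvature $\Omega:\Lambda^2\D\to TM/\D$ then vanishes on the image of $du$. Accordingly, a \emph{formal horizontal immersion} is a fiberwise injective bundle map $T\Sigma\to\D$ with $\Omega$-isotropic image. It is \emph{$\Omega$-regular} if its image satisfies a rank condition (Definition~\ref{def:regular}), under which the linearized horizontality equation can be solved algebraically. Regularity forces $n\ge k(p+1)$.

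Gromov \cite{Gr86,Gr96} proved the $h$-principle for $\Omega$-regular horizontal immersions of open manifolds. His approximation theorem for closed manifolds requires \emph{overregularity}: each tangent plane has to lie in a regular isotropic plane of dimension $k+1$, which forces $n\ge(k+1)(p+1)$. He expected that this could be relaxed \cite[p.~259]{Gr96}. Bhowmick \cite{Bh1} records the problem in the following form.

\begin{conj*}
For any distribution with $\dim M\ge(k+1)p$, the $\Omega$-regular horizontal immersions $\Sigma\to M$ satisfy the complete $h$-principle.
\end{conj*}

In \cite{Bh2} the conjectured bound is given as $\dim M\ge (k+1)(p+1)$. Overregularity is known to be unnecessary for contact structures \cite{Du,Gr86}, and for the corank $2$ fat distributions of degree $2$ studied by Bhowmick and Datta \cite{BD}. For quaternionic contact structures, \cite{BD} gives the $h$-principle when $n\ge4k+4$, which leaves out the critical case $n=4k$. Horizontal curves are treated in \cite{PS,Bh1,MP}, and integral submanifolds of jet spaces in \cite{PT}.

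The conjecture cannot hold literally, whatever the lower bound on $\dim M$, because an elementary obstruction can force a closed horizontal submanifold to have non-regular points (Example~\ref{ex:jet}). Our goal is to show that, once such points are allowed in the resulting immersion, every distribution has the expected flexibility.

\begin{theorem*}
Let $\D$ be any smooth distribution and $\Sigma$ any manifold. Every formal $\Omega$-regular horizontal immersion $T\Sigma\to\D$ is homotopic, through formal horizontal immersions, to a genuine horizontal immersion which is $C^0$-close to its base map.
\end{theorem*}

The parametric and relative statement is Theorem~\ref{thm:main}. When all isotropic $k$-planes are regular, it gives a weak homotopy equivalence between genuine and formal horizontal immersions (Corollary~\ref{cor:complete}). This applies to quaternionic contact structures for all $4k\le n$.

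The proof begins by making a solution double back on itself many times. This pleating goes back to Po\'enaru \cite{Po}, and it is known to produce folded or wrinkled solutions of microflexible relations \cite{Gr86,FPT}. The difficulty is to remove the folds, since turning around may require passing through non-regular planes. We prove that the horizontality operator is infinitesimally invertible on a whole neighborhood of the jets of a pleated map (Theorem~\ref{thm:inversion}). The inverse is found from the adjoint equation, following \cite[\S2.3.8]{Gr86} and \cite{Bh1}. For a single analytic operator, its existence reflects the principle that the support of a $D$-module has characteristic conormals (see \cite{Ka}). The new ingredient is a version of this principle that is uniform over all smooth perturbations (Proposition~\ref{prop:propagation}).

Section~\ref{sec:prelim} contains definitions and the theorems of Gromov that we use. In Section~\ref{sec:pleat} we invert the linearized operator near pleated maps and remove their folds. The $h$-principle is proved in Section~\ref{sec:hprin}.

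\section{Regular Horizontal Immersions}\label{sec:prelim}
Put $Q=TM/\D$. The curvature is $\Omega(X,Y)=-[X,Y]\bmod\D$. If $\D=\ker\lambda$ for an $\R^p$-valued $1$-form $\lambda$, then $\Omega=d\lambda|_\D$. Families of smooth maps are continuous in the compact-open $C^\infty$ topology, and $\Op K$ denotes an unspecified neighborhood of $K$.

\begin{defn}\label{def:regular}
For a subspace $E\subset\D_y$, let $E^\Omega$ be the kernel of
\[\D_y\longrightarrow\hom(E,Q_y),\qquad \xi\longmapsto\Omega(\xi,\cdot)|_E .\]
We call $E$ \emph{isotropic} if $E\subset E^\Omega$, and \emph{regular} if this map is onto.
\end{defn}

Subspaces of a regular space are regular. Let $\Rel\subset J^1(\Sigma,M)$ consist of the injective maps $T_x\Sigma\to\D_y$ with isotropic image, and let $\Rreg\subset\Rel$ consist of those with regular image. The holonomic sections of $\Rel$ and $\Rreg$ are the horizontal immersions and the $\Omega$-regular horizontal immersions.

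\begin{example}\label{ex:jet}
Let $p\ge2$. On $J^1(\R^k,\R^p)\times\R^l$ take $\lambda^j=dz^j-\sum_iy^j_i\,dx^i$ for $1\le j\le p$. Let $E$ be a regular isotropic $k$-plane and put $c=\dim(E\cap\ker dx)$. By regularity, the covectors $d\lambda^j(v,\cdot)$ with $v\in E\cap\ker dx$ span a space of dimension $cp$. They are combinations of the $dx^i$ that annihilate $E$, so $cp\le c$ and $c=0$.

Thus an $\Omega$-regular horizontal immersion projects to a local diffeomorphism into $\R^k$, and no closed $k$-manifold has one. However, the plane spanned by the $\partial_{x^i}$ at the origin is regular and isotropic, so $\Rreg$ has a section over the $k$-torus. Here $l$ is arbitrary.
\end{example}

\begin{example}\label{ex:quat}
For a quaternionic contact structure, $p=3$ and locally $\Omega=(g(I_j\cdot,\cdot))_{j=1}^3$. Here $g$ is a metric on $\D$, and $I_1,I_2,I_3$ are orthogonal complex structures satisfying the quaternion relations. If $E$ is isotropic, then $E,I_1E,I_2E,I_3E$ are mutually orthogonal. Hence every isotropic subspace is regular.
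\end{example}

Call a horizontal map $u$ an \emph{$\Omega$-immersion} if $\Omega(du(X),\cdot)\ne0$ on $\D$ for every tangent vector $X\neq0$. Every $\Omega$-regular horizontal immersion has this property. It lets us work in Euclidean space.

\begin{lemma}\label{lem:lift}
There are an open set $M'\subset\R^N$, a submersion $\pi:M'\to M$, and an $\R^p$-valued form $\lambda$ on $M'$ with kernel $d\pi^{-1}(\D)$, with the following properties.
\begin{enumerate}
\item A compact family of $\Omega$-regular horizontal immersions into $M$, along which $Q$ is trivial, lifts to such a family in $M'$.
\item The projection of an $\Omega$-immersion into $M'$ is a horizontal immersion.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed the frame bundle of $Q$ in some $\R^N$, and let $M'$ be a tubular neighborhood of it. The pullback of $Q$ to $M'$ has a tautological trivialization, which defines $\lambda$. A trivialization of $Q$ along a family gives a lift. Both assertions follow because the curvature of $\ker\lambda$ is the pullback of $\Omega$.
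\end{proof}

A differential operator $\mathfrak D$ is \emph{infinitesimally invertible} over an open set $\mathcal S$ of jets if the following holds. At every section $u$ with jets in $\mathcal S$, the linearization of $\mathfrak D$ has a right inverse which is a linear differential operator, with coefficients given by fixed smooth functions of a finite jet of $u$. We use Gromov's implicit function theorem, including its locality property, in the following form.

\begin{theorem}[{\cite[\S2.3.2]{Gr86}}]\label{thm:ift}
Let $\mathfrak D$ be infinitesimally invertible over $\mathcal S$, and let $K\subset\operatorname{int}K'$ be compact subsets of the interior of the domain. To each section $u$ with jets in $\mathcal S$, and each sufficiently $C^\infty$-small $g$ supported in $K$, one can assign a section $u[g]$ with jets in $\mathcal S$ such that
\[\mathfrak D(u[g])=\mathfrak D(u)+g,\qquad u[0]=u,\qquad u[g]=u\ \text{ outside }K'.\]
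The admissible pairs $(u,g)$ form an open set, and $u[g]$ depends continuously on the pair.
\end{theorem}

The theorem also applies to an operator $\mathfrak D(c,u)$ that depends on auxiliary functions $c$ and is infinitesimally invertible in $u$, and it then leaves $c$ unchanged. To see this, apply it to $(c,u)\mapsto(c,\mathfrak D(c,u))$.

\begin{theorem}[{\cite[\S\S2.2.2, 2.3.2]{Gr86}, \cite[\S4.2]{Gr96}; see also \cite{Pa,BD}}]\label{thm:open}
On an open manifold, the inclusion of the $\Omega$-regular horizontal immersions into $\Gamma\Rreg$ is a weak homotopy equivalence. Near a subpolyhedron of positive codimension in any manifold, the $h$-principle for $\Rreg$ holds in its parametric, relative and $C^0$-dense forms.
\end{theorem}

\section{Regularity of Pleated Maps}\label{sec:pleat}
In this section $M\subset\R^N$ is open and $\D=\ker\lambda$, where $\lambda=(\lambda^1,\dots,\lambda^p)$. The domain is $V=S\times[-1,1]$, with $S$ a closed $(k-1)$-manifold and $t$ the last coordinate. The operator $\mathfrak D(u)=u^*\lambda$ has linearization
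\[\mathfrak L_u\zeta=d(\lambda\zeta)+d\lambda(\zeta,du).\]
Choose a right inverse $Z_y$ of $\lambda_y$ and a projection $\Pi_y:\R^N\to\D_y$, both smooth in $y\in M$. The substitution $\zeta=Zh+\Pi\eta$ turns $\mathfrak L_u$ into an operator of the form
\begin{equation}\label{eq:standard}
\mathfrak L_{A,B}(h,\eta)=dh+Bh+A\eta,\qquad h:V\to\R^p,\quad\eta:V\to\R^N,
\end{equation}
where $A=d\lambda(\Pi\,\cdot,du)$ and $B=d\lambda(Z\,\cdot,du)$ are matrix-valued $1$-forms. At the jet of an $\Omega$-regular horizontal immersion $A$ is onto, so $\mathfrak D$ is infinitesimally invertible near it.

\subsection{Removing the Folds}
\begin{defn}\label{def:pleated}
A horizontal map $U:V\to M$ is \emph{pleated} if $\partial_tU=\alpha(t)\,v$ for a smooth function $\alpha$ and a smooth vector field $v$ along $U$, where
\begin{itemize}
\item the zeros of $\alpha$ have finite order and lie in $(-1,1)$;
\item $dU(TS)+\R v$ is a regular isotropic $k$-plane at every point.
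\end{itemize}
In a family of pleated maps, $\alpha$ and $v$ are also required to vary continuously.
\end{defn}

The basic example is $w(x,\varphi(t))$, where $w$ is an $\Omega$-regular horizontal immersion and $\varphi'$ has zeros of finite order. The main result of this section is the following.

\begin{theorem}\label{thm:inversion}
Given a compact family of pleated maps, there are an integer $r$ and an open set $\mathcal O$ of $r$-jets of pairs $(A,B)$ with the following properties. The set $\mathcal O$ contains the jets of the coefficients of $\mathfrak L_U$ for every $U$ in the family. For every pair $(A,B)$ with jets in $\mathcal O$, the operator \eqref{eq:standard} has a differential right inverse $\mathfrak M_{A,B}$, whose coefficients are fixed smooth functions of $j^r(A,B)$.
\end{theorem}

We first deduce that pleated maps can be perturbed to immersions.

\begin{corr}\label{cor:unfold}
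Let $U_\omega$ be a family of pleated maps parametrized by a compact metric space $T$. Let $T_0\subset T$ be a closed set over which $\alpha_\omega$ has no zeros. Then the family can be $C^\infty$-approximated by a family of horizontal $\Omega$-immersions that agrees with $U_\omega$ near $\partial V$, and on all of $V$ for $\omega\in T_0$.
\end{corr}
\begin{proof}
Put $\tau=dU(TS)$. By regularity, we can choose a field $e$ in $\D$ along $U$ with
\[e\in\tau^\Omega,\qquad d\lambda(e,v)=(1,0,\dots,0).\]
By Theorem~\ref{thm:inversion}, $\mathfrak L_{U_\omega}$ has a differential right inverse $\mathfrak M_\omega$ that is continuous in $\omega$.

\smallskip\noindent\underline{Step 1.} We construct fields $\xi_\omega$, continuous in $\omega$, supported in a fixed compact subset of the interior of $V$ and zero for $\omega\in T_0$, such that
\begin{equation}\label{eq:positive}
\mathfrak L_{U_\omega}\xi_\omega=0,\qquad d\lambda^1(\partial_t\xi_\omega,v_\omega)>0\ \text{ wherever }\alpha_\omega=0 .
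\end{equation}
Fix $\omega_0\in T$, write $U=U_{\omega_0}$, and let $t_0$ be a zero of $\alpha_{\omega_0}$. We solve $\mathfrak L_U\zeta=0$ in formal power series in $t-t_0$, with coefficients smooth on $S$. Write $\zeta=Zh+\eta$ with $\eta\in\D$. The components of the equation along $S$ read
\[d\lambda(\eta,d_SU)=-d_Sh-d\lambda(Zh,d_SU).\]
Since $\tau$ is regular, they are solved by $\eta=\eta(h)+(t-t_0)e$, where $\eta(h)$ is the solution of least norm. It is linear in $h$ and involves no $t$-derivatives. The remaining component is
\[\partial_th=-d\lambda(\zeta,\partial_tU).\]
With $h(\cdot,t_0)=0$, it determines the Taylor coefficients of $h$ recursively. As $\zeta(\cdot,t_0)=0$, we have $h=O((t-t_0)^2)$. Hence $\zeta=(t-t_0)e+O((t-t_0)^2)$.

The function $\alpha_{\omega_0}$ has finitely many zeros. By Borel's lemma, there is a field $\zeta$, compactly supported in the interior of $V$, with these Taylor series at all of them. Put
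\[\xi_\omega=\zeta-\mathfrak M_\omega\mathfrak L_{U_\omega}\zeta .\]
This lies in the kernel of $\mathfrak L_{U_\omega}$, and its support lies in that of $\zeta$. For $\omega=\omega_0$ it has the same Taylor series as $\zeta$ at each zero of $\alpha_{\omega_0}$. So \eqref{eq:positive} holds at $\omega_0$, and by compactness of $V$ it holds for all nearby $\omega$. Near $T_0$ we can take $\xi_\omega=0$. The conditions \eqref{eq:positive} are convex, so a finite partition of unity on $T$ completes the step.

\smallskip\noindent\underline{Step 2.} We integrate $\xi_\omega$. Consider the operator
\[\mathfrak E(U,\eps,\zeta)=\lambda_{U+\eps\zeta}(d\zeta)+\frac{\lambda_{U+\eps\zeta}-\lambda_U}{\eps}(dU),\]
with auxiliary functions $U$ and $\eps$. It extends smoothly over $\eps=0$, where it equals $\mathfrak L_U\zeta$. For constant $\eps$ we have $\eps\,\mathfrak E=\mathfrak D(U+\eps\zeta)-\mathfrak D(U)$. Its linearization in $\zeta$ is
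\[\dot\zeta\longmapsto\lambda_w(d\dot\zeta)+(\partial_{\dot\zeta}\lambda)_w(dU+\eps\,d\zeta),\qquad w=U+\eps\zeta .\]
Substituting $\dot\zeta=Z_wh+\Pi_w\eta$ gives an operator of the form \eqref{eq:standard}, whose coefficients are those of $\mathfrak L_U$ when $\eps\equiv0$. By Theorem~\ref{thm:inversion}, $\mathfrak E$ is infinitesimally invertible in $\zeta$ near the jets of the triples $(U_\omega,0,\xi_\omega)$.

For constant $\eps\to0$, the error $\mathfrak E(U_\omega,\eps,\xi_\omega)$ tends to $0$ uniformly in $\omega$, and it is supported in the support of $\xi_\omega$. Theorem~\ref{thm:ift} gives exact solutions $\zeta_{\omega,\eps}$ of $\mathfrak E(U_\omega,\eps,\cdot)=0$. They vanish near $\partial V$ and for $\omega\in T_0$, and they converge to $\xi_\omega$ in $C^\infty$, uniformly in $\omega$. The maps
\[U_{\omega,\eps}=U_\omega+\eps\,\zeta_{\omega,\eps}\]
are therefore horizontal.

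\smallskip\noindent\underline{Step 3.} We show that these maps are $\Omega$-immersions for all small $\eps>0$. Suppose that this fails along a sequence $\eps\to0$, at points of $T\times V$ which we may assume to converge. For small $\eps$, the space $\tau_\eps=dU_{\omega,\eps}(TS)$ is a regular $(k-1)$-plane. So failure implies that $d\lambda(\partial_tU_{\omega,\eps},\cdot)$ vanishes on $\tau_\eps^\Omega$. By regularity, these spaces converge to $\tau^\Omega$.

Divide $\partial_tU_{\omega,\eps}=\alpha v+\eps\,\partial_t\zeta_{\omega,\eps}$ by $(\alpha^2+\eps^2)^{1/2}$ and pass to a subsequence. At the limit point we obtain
\[d\lambda(\bar\alpha v+\bar\eps\,\partial_t\xi,\cdot)=0\ \text{ on }\tau^\Omega,\qquad\bar\alpha^2+\bar\eps^2=1 .\]
If $\bar\eps\ne0$, then $\alpha=0$ at the limit point, and evaluation on $v\in\tau^\Omega$ contradicts \eqref{eq:positive}. So $\bar\eps=0$. Evaluation on $e$ now gives $\bar\alpha=0$, a contradiction.
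\end{proof}

\subsection{The Adjoint Equation}
The openness in Theorem~\ref{thm:inversion} is not automatic. For instance, $(a,b)\mapsto\partial_1a+b+\eps\,\partial_2b$ has a differential right inverse for $\eps=0$. It has none for $\eps\neq0$, because its adjoint kills $e^{x_2/\eps}$. We therefore treat the coefficients as indeterminates.

Use local coordinates $(x_1,\dots,x_{k-1},t)$, with $\partial_k=\partial_t$, and let $A_i,B_i$ be the components of $A,B$. Let $\mathcal P$ be the polynomial ring over $\C$ in the entries of these matrices and all their derivatives. For $\mu=(\mu^1,\dots,\mu^k)$, where each $\mu^i$ has $p$ entries, the formal adjoint equation $\mathfrak L^*\mu=0$ reads
\begin{equation}\label{eq:adjoint}
\sum_{i=1}^k\partial_i\mu^i=\sum_{i=1}^kB_i^\dagger\mu^i,\qquad\sum_{i=1}^kA_i^\dagger\mu^i=0 .
\end{equation}
Let $\mathcal M$ be the left module, over the ring of differential operators with coefficients in $\mathcal P$, generated by the $kp$ entries of $\mu$ subject to \eqref{eq:adjoint}. Put
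\[J=\{g\in\mathcal P\mid g\mu=0\text{ in }\mathcal M\}.\]
Thus $g\in J$ means that $\mathfrak S\circ\mathfrak L^*=g\,\mathrm{Id}$ for a differential operator $\mathfrak S$ over $\mathcal P$. Taking adjoints, we get
\begin{equation}\label{eq:inverse}
\mathfrak L\circ(\mathfrak S^*\circ g^{-1})=\mathrm{Id}\qquad\text{wherever }g\ne0 .
\end{equation}
By the second equation in \eqref{eq:adjoint}, $J$ contains all $kp\times kp$ minors of $A$. Further elements will come from the following closure property.

\begin{defn}
A \emph{differential algebra} is a commutative $\C$-algebra with commuting derivations $\partial=(\partial_1,\dots,\partial_{k-1},\partial_t)$. A \emph{monic form} over it is a homogeneous polynomial $H(\nu_x,\nu_t)$ in $k$ variables, of some degree $d\ge1$, in which $\nu_t^d$ has coefficient $1$. An ideal $\fb$ is \emph{$H$-closed} if it is radical and $H(\partial g)\in\fb$ for every $g\in\fb$.
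\end{defn}

\begin{lemma}\label{lem:closed}
Let $m$ be a $(k-1)p\times(k-1)p$ minor of the matrix obtained by stacking $A_1,\dots,A_{k-1}$, with $m=1$ if $k=1$. Then the radical of $J\mathcal P[1/m]$ is $H$-closed for a monic form $H$ over $\mathcal P[1/m]$.
\end{lemma}
\begin{proof}
Consider the $p$ expressions $\sum\nu_i\mu^i$, together with the $(k-1)p$ entries of $\sum A_i^\dagger\mu^i$ indexed by the columns of the minor $m$. Write them as $\mathsf T(\nu)\mu$, with $\mathsf T(\nu)$ a square matrix. Its determinant is homogeneous of degree $p$ in $\nu$, and the coefficient of $\nu_t^p$ is $\pm m$. Put $H=\pm m^{-1}\det\mathsf T$, with the sign that makes it monic.

It suffices to show that each minimal prime $\fp$ over $J\mathcal P[1/m]$ is $H$-closed. Localize $\mathcal M$ at $\fp$; the derivations extend by the quotient rule. In this localization $\mu\neq0$, and every $g\in\fp$ has a power that kills $\mu$. Let $a\ge1$ be minimal with $g^a\mu=0$. The first equation in \eqref{eq:adjoint} gives
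\[0=\sum\partial_i(g^a\mu^i)=a\,g^{a-1}\sum(\partial_ig)\mu^i+g^a\sum B_i^\dagger\mu^i=a\sum(\partial_ig)\,g^{a-1}\mu^i .\]
Together with the second equation, this shows that $\mathsf T(\partial g)$ kills the nonzero vector $g^{a-1}\mu$. So its determinant is not a unit in the local ring, that is, $H(\partial g)\in\fp$.
\end{proof}

\subsection{Propagation of Zeros}
Fix $k$ and $d$. Let $R$ be the free differential algebra on an element $f$ and on the non-leading coefficients of a monic form $H$ of degree $d$. A $\C$-point of $R$ is a pair $z=(f,H)$ consisting of a series and a monic form over $\C[[x,t]]$. Convergence of points means convergence of each Taylor coefficient. For $\Theta\in R$, write $\Theta[z]$ for the series obtained by substitution, and $\Theta(z)$ for its constant term.

Let $\fa\subset R$ be the smallest $H$-closed ideal containing $f$, and let $\mathcal V=\mathcal V_{k,d}$ be its zero set. The set $\mathcal V$ is closed. We need three more facts.

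\smallskip\noindent(a) \emph{If $\fb$ is an $H$-closed ideal in a differential algebra and $f\in\fb$, then $\Theta(f,H)\in\fb$ for every $\Theta\in\fa$.} Indeed, the preimage of $\fb$ in $R$ is $H$-closed and contains $f$.

\smallskip\noindent(b) \emph{For nonzero constants $c,\rho,\sigma$, the set $\mathcal V$ is invariant under}
\[f\longmapsto c\,f(\rho x,\sigma t),\qquad H\longmapsto H\big(\rho x,\sigma t;\tfrac{\sigma}{\rho}\nu_x,\nu_t\big).\]
This follows from (a), applied to $R$ with the derivations $\rho\partial_x,\sigma\partial_t$.

\smallskip\noindent(c) \emph{Every minimal prime $\fp$ over $\fa$ is $H$-closed. If $s\notin\fp$, then every zero of $\fp$ is a limit of zeros of $\fp$ at which $s\ne0$.}

For the first assertion, take $g\in\fp$ and $q\notin\fp$ with $qg\in\fa$. Then $H(\partial(qg))\equiv q^dH(\partial g)$ modulo $g$, so $H(\partial g)\in\fp$.

For the second, let $R_r\subset R$ be generated by the derivatives of order at most $r$. Choose a countable algebraically closed field $\Bbbk\subset\C$ over which $s$ and all the ideals $\fp\cap R_r$ are defined. The points of the irreducible variety defined by $\fp\cap R_r$ that satisfy no further equation over $\Bbbk$ are dense in the classical topology, by Baire's theorem. Such a point is an embedding into $\C$ of the function field of this variety over $\Bbbk$. It extends to an embedding of the countable union of all these function fields. The extension is a zero of $\fp$ at which $s\ne0$. Letting $r\to\infty$ proves (c).

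\begin{prop}\label{prop:propagation}
The point $(f,H)$ does not lie in $\mathcal V$ in either of the following cases:
\begin{enumerate}
\item $H=\nu_t^d$ and $f(0,t)\not\equiv0$;
\item $H$ is arbitrary and $f$ is a power of $t$ times a unit.
\end{enumerate}
\end{prop}
\begin{proof}
Let $a$ be the order of $f(0,t)$. If $(f,H)\in\mathcal V$, then by (b) and closedness
\[z_a=(t^a,\nu_t^d)\in\mathcal V .\]
In case (1), let $\rho\to0$ and then $\sigma\to0$. In case (2), let $\sigma\to0$ and then $\rho\to0$. In both cases $c$ is chosen to normalize the coefficient of $t^a$.

We prove that $z_a\notin\mathcal V$ by induction on the pair $(k,a)$ in lexicographic order, for all $d$ at once. The case $a=0$ is clear, since $f\in\fa$. If $k=1$, then $H(\partial g)=(\partial_tg)^d$, so $\fa$ is stable under $\partial_t$ and contains $\partial_t^af$. Now let $k\ge2$ and $a\ge1$, and suppose that $z_a\in\mathcal V$. We shall lower the multiplicity, obtain a second equation, and use it to eliminate one variable.

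\smallskip\noindent\underline{Step 1.} \emph{There is a point $z'=(f',\nu_t^d)\in\mathcal V$ such that $f'-t^a$ is a nonzero polynomial of total degree less than $a$.}

Take a minimal prime over $\fa$ that vanishes at $z_a$. It does not contain $g=\partial_t^{a-1}f$, because $H(\partial g)(z_a)=(a!)^d\ne0$. By (c), there are points $z_j=(f_j,H_j)\in\mathcal V$ converging to $z_a$, with $g(z_j)\neq0$. In terms of the Taylor coefficients $f_{j,\gamma}$ of $f_j$, put
\[\rho_j=\max_{|\gamma|<a}|f_{j,\gamma}|^{1/(a-|\gamma|)} .\]
Then $\rho_j>0$ and $\rho_j\to0$. Apply (b) with $\rho=\sigma=\rho_j$ and $c=\rho_j^{-a}$. The coefficients of degree less than $a$ now have maximum modulus $1$. The remaining part of the series tends to $t^a$, and the form tends to $\nu_t^d$. A convergent subsequence gives $z'$.

\smallskip\noindent\underline{Step 2.} \emph{There are $\Theta\in\fa$ and $\beta_1,\beta_2\in\C[x,t]$ such that}
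\begin{equation}\label{eq:resultant}
\Delta=\beta_1f'+\beta_2\,\Theta[z']
\end{equation}
\emph{is a nonzero polynomial in $x$ alone.}

Since $f'$ is monic in $t$ of degree $a$, its irreducible factors are monic in $t$. If one of them had multiplicity $a$, we would have $f'=(t-\phi(x))^a$. The degree bound in Step 1 makes $\phi$ constant, and $f'(0)=0$ then gives $f'=t^a$, which is excluded. So all the multiplicities are less than $a$.

At a general point of each component of $\{f'=0\}$, the polynomial $f'$ therefore vanishes to order less than $a$ in the $t$-direction. By case (1) of the induction hypothesis, the Taylor expansion of $z'$ at this point is not in $\mathcal V$. A general linear combination of finitely many elements of $\fa$ thus gives $\Theta\in\fa$ for which the polynomial $\Theta[z']$ is coprime to $f'$. Let $\Delta$ be their resultant with respect to $t$. Note that $\Delta(0)=0$, because $z'\in\mathcal V$.

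\smallskip\noindent\underline{Step 3.} \emph{The point $z'$ is a limit of points $z_j=(f_j,H_j)$ for which there is a smooth formal germ $Y_j$ through the origin, whose ideal $I_j\subset\C[[x,t]]$ is $H_j$-closed and contains $f_j$.}

Take a minimal prime $\fp$ over $\fa$ that vanishes at $z'$. Choose $g_1,\dots,g_l\in\fp$ whose gradients are linearly independent modulo $\fp$, with $l$ maximal. Let $s\notin\fp$ be an $l\times l$ minor of these gradients. By (c), choose zeros $z_j$ of $\fp$ with $z_j\to z'$ and $s(z_j)\ne0$. The ideal $I_j=(g_1[z_j],\dots,g_l[z_j])$ defines a smooth germ $Y_j$.

Border the minor $s$ by the row $\partial g$ and by one of the $k-l$ remaining columns. The resulting determinants define $k-l$ derivations in the argument $g$. They kill $g_1,\dots,g_l$, and they preserve $\fp$ by the maximality of $l$. After substitution of $z_j$ they form a frame tangent to $Y_j$. For $g\in\fp$, all iterated derivatives of $g[z_j]$ along this frame vanish at the origin. Hence
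\begin{equation}\label{eq:leaf}
g[z_j]\in I_j\qquad\text{for all }g\in\fp .
\end{equation}
In particular $f_j\in I_j$.

For all constants $c_i$ we have $H(\sum c_i\,\partial g_i)\in\fp$. So each coefficient of this polynomial in $(c_1,\dots,c_l)$ lies in $\fp$. If instead the $c_i$ are power series, then $\partial(\sum c_i\,g_i[z_j])\equiv\sum c_i\,\partial g_i[z_j]$ modulo $I_j$. Now \eqref{eq:leaf} shows that the prime ideal $I_j$ is $H_j$-closed.

\smallskip\noindent\underline{Step 4.} \emph{Elimination.} In the differential algebra of all sequences $(g_j)$ of formal power series, consider the ideal
\[\fb=\{(g_j)\mid\text{the order of vanishing of }g_j|_{Y_j}\text{ at the origin tends to }\infty\}.\]
It is radical, because each $Y_j$ is smooth. It is closed for the form $(H_j)$, because $I_j$ is $H_j$-closed and differentiation lowers orders by at most one. By \eqref{eq:leaf}, it contains $(f_j)$ and $(\Delta_j)$, where
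\[\Delta_j=\beta_1f_j+\beta_2\,\Theta[z_j]\longrightarrow\Delta .\]
These properties persist when $f_j,H_j,\Delta_j$ are truncated at degrees tending to infinity. If the degrees grow slowly enough, the truncations converge uniformly on the unit polydisc to $f',\nu_t^d,\Delta$. We replace the series by these truncations.

Make a linear change of the variables $x$, and write $x=(x',\varsigma)$ with $\varsigma\in\C$, so that $\Delta(0,\varsigma)$ has a zero of finite order $b\ge1$ at $\varsigma=0$. Choose a small polydisc on which this is its only zero, and shrink it in the variables $(x',t)$. For large $j$, Weierstrass preparation shows that $\Delta_j$ is a unit times a monic polynomial $w_j$ of degree $b$ in $\varsigma$. The $w_j$ converge to the corresponding polynomial for $\Delta$. Discarding finitely many $j$, we have $(w_j)\in\fb$. Define resultants with respect to $\varsigma$, that is, products over the $b$ roots of $w_j$:
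\[\tilde f_j=\operatorname{Res}(w_j,f_j),\qquad\tilde H_j(\nu_{x'},\nu_t)=\operatorname{Res}\big(w_j,H_j(\nu_{x'},0,\nu_t)\big).\]
They are holomorphic in $(x',t)$, and $\tilde H_j$ is a monic form of degree $db$.

Let $\tilde\fb$ consist of the sequences in $\fb$ that do not involve $\varsigma$. This is a radical ideal in the algebra of sequences of series in $(x',t)$. A resultant lies in the ideal generated by its two arguments. Hence $(\tilde f_j)\in\tilde\fb$, and $\tilde\fb$ is closed for the form $(\tilde H_j)$.

By (a), each equation of $\mathcal V_{k-1,db}$ vanishes at $(\tilde f_j,\tilde H_j)$ for all large $j$. So the limit $(\tilde f,\nu_t^{db})$ lies in $\mathcal V_{k-1,db}$. But $\Delta$ does not depend on $t$, so for $x'=0$ all the limiting roots are $\varsigma=0$. Therefore
\[\tilde f(0,t)=f'(0,t)^b\not\equiv0 .\]
This contradicts case (1) in dimension $k-1$.
\end{proof}

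\begin{proof}[Proof of Theorem~\ref{thm:inversion}]
Fix a map $U$ in the family and a point of $V$. Choose coordinates centered there, using a translate of $t$. By Definition~\ref{def:pleated}, $A_k=\alpha(t)A_k'$, and the matrix obtained by stacking $A_1,\dots,A_{k-1},A_k'$ is onto. So some $kp\times kp$ minor $f\in J$ of $A$ evaluates along $U$ to $\alpha(t)^p$ times a function that is nonzero at the origin. Its Taylor series is a power of $t$ times a unit. Moreover, some minor $m$ as in Lemma~\ref{lem:closed} is nonzero at the origin. Let $H$ be the corresponding monic form.

By Proposition~\ref{prop:propagation}(2), some $\Theta\in\fa$ is nonzero at the Taylor expansion of $(f,H)$ along $U$. By (a) and Lemma~\ref{lem:closed}, $\Theta(f,H)$ lies in the radical of $J\mathcal P[1/m]$. Taking a power and clearing denominators, we obtain $g\in J$ which is nonzero at the given jet. Replacing $g$ by $g\bar g$, we may assume that $g$ has real coefficients and is nonnegative on real jets.

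Cover $V$ by finitely many compact pieces of coordinate charts. On each piece, compactness allows us to add finitely many such elements to obtain one that is positive along the whole family. Formula \eqref{eq:inverse}, with the real part of $\mathfrak S$, gives a right inverse $\mathfrak M_i$ near these jets. If $\{\chi_i\}$ is a partition of unity subordinate to the pieces, then $\sum\mathfrak M_i\circ\chi_i$ is the required right inverse.
\end{proof}

\subsection{A Toy Case}
In Example~\ref{ex:jet}, take $k=1$, $p=2$ and $l=0$. The curves
\[x=t^2,\qquad(y^1,y^2)=(\eps t,0),\qquad(z^1,z^2)=(\tfrac23\eps t^3,0)\]
are horizontal. The curve is pleated for $\eps=0$, and it is an immersion for $\eps\ne0$. In both cases it fails to be $\Omega$-regular at $t=0$. For any nearby curve, the adjoint equation includes $\dot\mu=0$ and $\dot x\mu=0$. Differentiating gives $\ddot x\mu=0$, and $\ddot x$ is close to $2$, so the linearization is invertible there.

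For $k\ge2$, the adjoint equation expresses $\partial_t\mu$ through derivatives along $S$, and repeated differentiation introduces more of them. Proposition~\ref{prop:propagation} shows that they can be eliminated.

\section{The $h$-Principle for Horizontal Immersions}\label{sec:hprin}
We return to an arbitrary distribution $\D$ on an arbitrary manifold $M$.

\begin{theorem}\label{thm:main}
Let $P=[0,1]^\ell$ with $\ell\ge0$, and let $C\subset\Sigma$ be closed. Let $F:P\to\Gamma\Rreg$ be a family that is holonomic on $\Op C$ for all parameters, and holonomic on $\Sigma$ for parameters in $\partial P$. Then $F$ is homotopic in $\Gamma\Rel$, relative to $\partial P$ and $\Op C$, to a family of horizontal immersions. If $\ell=0$, the base maps of the homotopy can be kept arbitrarily $C^0$-close to the base map of $F$.
\end{theorem}

We first show that a deformation of regular solutions can be cut off across a hypersurface.

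\begin{prop}\label{prop:cutoff}
Let $V=S\times[-1,1]$, with $S$ a closed $(k-1)$-manifold. Let $u_{q,s}:V\to M$, for $(q,s)\in P\times[0,1]$, be a family of $\Omega$-regular horizontal immersions along which $Q$ is trivial. Then there is a family of horizontal immersions $\tilde u_{q,s}:V\to M$ such that
\[\tilde u_{q,0}=u_{q,0},\qquad\tilde u_{q,s}=u_{q,0}\ \text{ near }t=-1,\qquad\tilde u_{q,s}=u_{q,s}\ \text{ near }t=1 .\]
\end{prop}
\begin{proof}
By Lemma~\ref{lem:lift}, we may work in the setting of Section~\ref{sec:pleat}, provided that we produce $\Omega$-immersions. All choices below are continuous in $q$, which we omit.

For an integer $L\ge2$, put $s_j=\min(s,j/L)$ for $0\le j\le L$. Let $\chi(t)$ be a smooth function equal to $0$ for $t\le-1/8$ and to $1$ for $t\ge1/8$. As $L\to\infty$, the maps $(1-\chi)u_{s_{j-1}}+\chi u_{s_j}$ become uniformly $C^\infty$-close to members of the given family. They are horizontal for $|t|\ge1/8$. For $L$ large, Theorem~\ref{thm:ift} corrects them to $\Omega$-regular horizontal immersions $w_j$, continuous in $s$, with
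\[w_j=u_{s_{j-1}}\ \text{ for }t\le-\tfrac14,\qquad w_j=u_{s_j}\ \text{ for }t\ge\tfrac14 .\]
Moreover, $w_j=u_{s_j}$ everywhere if $s_{j-1}=s_j$.

Choose a smooth function $\varphi:[-1,1]\to[-1,1]$ with the following properties.
\begin{itemize}
\item It is the identity on $[-1,1/3]$ and near $1$.
\item It has $L$ increasing and $L-1$ decreasing branches. Its interior maxima have the value $1/2$, and its interior minima have the value $-1/2$.
\item Near each point where $\varphi'\le0$, the function $\varphi'$ is real analytic and nonconstant.
\end{itemize}
Put $\varphi_b(t)=(1-b)t+b\,\varphi(t)$ for $b\in[0,1]$. At a zero of $\varphi_b'$ we have $b>0$ and $\varphi'\le0$, so the zero has finite order.

For $s\le1/L$, define
\[U_s(x,t)=\begin{cases}w_1(x,t),&t\le1/3,\\ u_s(x,\varphi_{Ls}(t)),&t\ge1/4.\end{cases}\]
For $s\ge1/L$, define
\[U_s(x,t)=\begin{cases}w_j(x,\varphi(t))&\text{on the $j$-th increasing branch},\\ u_{s_j}(x,\varphi(t))&\text{on the $j$-th decreasing branch}.\end{cases}\]
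In the second definition, the formulas for adjacent branches agree near each extremum of $\varphi$. The two definitions agree at $s=1/L$, where $w_j=u_s$ for all $j\ge2$.

Thus $U_s$ is a continuous family of pleated maps, with $\alpha=\varphi_b'$ and $b=\min(Ls,1)$. It has the required values for $s=0$ and near $t=\pm1$. Apply Corollary~\ref{cor:unfold} with $T_0=P\times\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Triangulate $\Sigma$ so finely that the simplices meeting $C$ lie in the region where $F$ is holonomic. By Theorem~\ref{thm:open}, a homotopy in $\Gamma\Rreg$, relative to $\partial P$ and to these simplices, makes $F$ holonomic near the $(k-1)$-skeleton. Each remaining $k$-simplex then contains a smooth closed ball $B$ such that $F$ is holonomic near the complement of $\operatorname{int}B$ in that simplex. It suffices to treat each ball relative to a neighborhood of $S=\partial B$.

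For a compact set $K$, let $\Phi(K)$ and $\Psi(K)$ be the spaces of germs along $K$ of $\Omega$-regular horizontal immersions and of sections of $\Rreg$. By Theorem~\ref{thm:open}, $\Phi(K)\to\Psi(K)$ is a weak homotopy equivalence for $K=B$ and for $K=S$. The restriction $\Psi(B)\to\Psi(S)$ is a Serre fibration, as one sees by cutting off the time of a homotopy. The same is true for sections of $\Rel$.

Put $T=P\times[0,1]$ and $T_0=(P\times\{0\})\cup(\partial P\times[0,1])$. The equivalence for $B$ gives a map $G:T\to\Psi(B)$ that equals $F$ on $P\times\{1\}$ and is holonomic over $T_0$. Its restriction to $\Op S$ is holonomic over all of $\partial T$. Using the equivalence for $S$ and the fibration property, we deform $G$ relative to $\partial T$ so that it becomes holonomic near $S$ for all parameters. The bundle $Q$ is trivial along $G$, because $T\times B$ is contractible.

The pair $(T,T_0)$ is homeomorphic to $(P\times[0,1],P\times\{0\})$. Use such a homeomorphism to label the parameters $(q,s)$. Apply Proposition~\ref{prop:cutoff} on a thin collar of $S$ in $B$, with $t=1$ corresponding to $S$. Extend the result over the rest of $B$ by the holonomic section $G_{q,0}$. We obtain a family $\tilde u$ of horizontal immersions of $\Op B$, parametrized by $T$, whose $1$-jets agree with $G$ near $S$ and over $T_0$.

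Now $G$ and $j^1\tilde u$ are families of sections of $\Rel$ which lift the same family of germs along $S$, and they agree over $T_0$. Since $T_0$ is a deformation retract of $T$, the fibration property gives a homotopy between them relative to $\Op S$ and $T_0$. Its restriction to the original face $P\times\{1\}$ is the required homotopy of $F$ over $B$.

Finally, suppose $\ell=0$. Choose the triangulation so fine that the base map of $F$ sends each simplex into a small open subset of $M$. The homotopy near the skeleton can be taken $C^0$-small. Carry out the argument for each ball with the corresponding open subset as the target.
\end{proof}

The case $\ell=1$ shows that two $\Omega$-regular horizontal immersions which are homotopic in $\Gamma\Rreg$ are homotopic through horizontal immersions. The case $\ell=0$ gives closed horizontal submanifolds from a single linear-algebraic condition.

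\begin{corr}
If $\D_y$ contains a regular isotropic $k$-plane, then every parallelizable $k$-manifold has a horizontal immersion into every neighborhood of $y$.
\end{corr}
\begin{proof}
A parallelization gives a section of $\Rreg$ whose base map is constantly $y$. Apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Quaternionic Contact Structures}
When $\Rel=\Rreg$, the input and output of Theorem~\ref{thm:main} belong to the same class.

\begin{corr}\label{cor:complete}
Suppose that every isotropic $k$-plane of $\D$ is regular. Then, for every $k$-manifold $\Sigma$, the space of horizontal immersions $\Sigma\to M$ is weakly homotopy equivalent to $\Gamma\Rel$. The relative and $C^0$-dense $h$-principles also hold. In particular, this is the case for every quaternionic contact structure of rank at least $4k$.
\end{corr}
\begin{proof}
Theorem~\ref{thm:main} says that all the relative homotopy groups of the inclusion vanish, and it contains the relative and $C^0$-dense statements. For the last assertion, see Example~\ref{ex:quat}.
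\end{proof}

In the critical dimension we get a quaternionic counterpart of the classification of Legendrian immersions.

\begin{corr}
A $k$-manifold $\Sigma$ has a horizontal immersion into the quaternionic Heisenberg group $\mathbb H^k\times\operatorname{Im}\mathbb H$ if and only if $T\Sigma\otimes\mathbb H$ is a trivial quaternionic bundle. In that case, the space of these immersions is weakly homotopy equivalent to the space of continuous maps $\Sigma\to\mathrm{Sp}(k)$.
\end{corr}
\begin{proof}
The group is contractible, and translation identifies the fibers of $\D$ with $\mathbb H^k$. A real subspace is isotropic exactly when the quaternionic Hermitian product is real on it. Fix a metric on $\Sigma$. Polar decomposition retracts the isotropic monomorphisms $T\Sigma\to\mathbb H^k$ onto the isometric ones. By $\mathbb H$-linear extension, these are the unitary trivializations of $T\Sigma\otimes\mathbb H$. If one exists, they correspond to the maps $\Sigma\to\mathrm{Sp}(k)$.
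\end{proof}

\begin{remark}
Example~\ref{ex:jet} shows that ``horizontal immersions'' cannot be replaced by ``$\Omega$-regular horizontal immersions'' in the conclusion of Theorem~\ref{thm:main}. For $\ell=0$, the immersion we construct is $\Omega$-regular outside thin neighborhoods of finitely many disjoint spheres in each $k$-simplex. The theorem makes no assertion about formal solutions that are not regular. Outside the situation of Corollary~\ref{cor:complete}, it therefore does not determine the homotopy type of the space of all horizontal immersions.
\end{remark}

\begin{thebibliography}{FPT}
\bibitem[Bh1]{Bh1} A. Bhowmick, \emph{The $h$-principle for maps transverse to bracket-generating distributions}, Pacific J. Math. \textbf{330} (2024), no.~2; arXiv:2205.04323.
\bibitem[Bh2]{Bh2} A. Bhowmick, \emph{On horizontal immersions of discs in fat distributions of type $(4,6)$}, J. Topol. Anal. \textbf{16} (2024), 125--153.
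\bibitem[BD]{BD} A. Bhowmick and M. Datta, \emph{Existence of horizontal immersions in fat distributions}, Internat. J. Math. \textbf{34} (2023), no.~10; arXiv:2007.02058.
\bibitem[Du]{Du} T. Duchamp, \emph{The classification of Legendre immersions}, preprint, 1984.
\bibitem[FPT]{FPT} A. Fokma, \'A. del Pino and L. Toussaint, \emph{Wrinkling and Haefliger structures}, arXiv:2309.15715.
\bibitem[Gr1]{Gr86} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.
\bibitem[Gr2]{Gr96} M. Gromov, \emph{Carnot--Carath\'eodory spaces seen from within}, in: Sub-Riemannian Geometry, Progr. Math. \textbf{144}, Birkh\"auser, 1996, 79--323.
\bibitem[Ka]{Ka} M. Kashiwara, \emph{$D$-modules and Microlocal Calculus}, Amer. Math. Soc., 2003.
\bibitem[MP]{MP} J. Mart\'inez-Aguinaga and \'A. del Pino, \emph{Classification of tangent and transverse knots in bracket-generating distributions}, arXiv:2210.00582.
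\bibitem[Pa]{Pa} P. Pansu, \emph{Submanifolds and differential forms on Carnot manifolds, after M. Gromov and M. Rumin}, arXiv:1604.06333.
\bibitem[PS]{PS} \'A. del Pino and T. Shin, \emph{Microflexibility and local integrability of horizontal curves}, Math. Nachr. (2024), doi:10.1002/mana.202200306.
\bibitem[PT]{PT} \'A. del Pino and L. Toussaint, \emph{Wrinkling $h$-principles for integral submanifolds of jet spaces}, arXiv:2112.14720.
\bibitem[Po]{Po} V. Po\'enaru, \emph{On regular homotopy in codimension $1$}, Ann. of Math. \textbf{83} (1966), 257--265.
\end{thebibliography}

\end{document}
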